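\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}
\title[Volume entropy rigidity without a curvature assumption]{An integral inequality for the volume entropy and rigidity without a curvature assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $M^n$, $n\geq2$, be a closed connected smooth Riemannian manifold. Fix a point $o$ in its universal covering $\widetilde M$ and write $B_r=B(o,r)$. The volume entropy is the limit
\[
v=\lim_{r\to\infty}\frac1r\ln\vol B_r,
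\]
which exists by Manning \cite{M1}. If $\Ric\geq-(n-1)$, then $v\leq n-1$, and Ledrappier and Wang \cite{LW} proved that equality forces $M$ to be hyperbolic. Their theorem has been taken up in several ways:
\begin{itemize}
\item Liu \cite{Liu} found a shorter proof;
\item Chen, Rong and Xu \cite{CRX} proved almost rigidity under a diameter bound, which cannot be omitted \cite{SS};
\item there are versions for finite volume quotients of bounded curvature \cite{BMZ}, for RCD spaces \cite{CD}, and for integral Ricci bounds \cite{CX}.
\end{itemize}
All of these assume the sharp lower Ricci bound, either exactly or up to an error which is small in $L^p$.

In this paper we remove the curvature assumption altogether. Suppose $v>0$, and let $\varphi_t$ be the geodesic flow. For $x\neq o$ outside the cut locus of $o$, let $w_x$ be the initial unit vector of the minimizing geodesic from $o$ to $x$. Let $\alpha_r$ be the distribution of $w_x$, projected to the unit tangent bundle $SM$, when $x$ is uniformly distributed in $B_r$. Throughout, $\mu$ denotes any weak limit, along a sequence $r\to\infty$, of
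\[
\mu_r=\frac1r\int_0^r(\varphi_t)_*\alpha_r\,dt .
\]
It is an invariant probability measure, carried by geodesics whose lifts are lines, i.e.\ globally minimizing. In negative curvature it is the Bowen--Margulis measure. We regard $\Ric$ as a function on $SM$.

\begin{theorem}\label{main}
For every closed Riemannian manifold $M^n$ with $v>0$,
\begin{equation}\label{ineq}
v^2\leq-(n-1)\int_{SM}\Ric\,d\mu .
\end{equation}
Equality holds if and only if $M$ has constant sectional curvature.
\end{theorem}

For metrics without conjugate points, inequalities of this kind go back to Freire and Ma\~n\'e \cite{FM}; see also \cite{M2,T}. The main point of Theorem \ref{main} is the equality case. There is no Laplacian comparison to work with, and a priori $\mu$ may be singular and may miss open subsets of $M$. One cannot replace $\mu$ by the Liouville measure, since even a pointwise scalar curvature bound does not give the hyperbolic bound on $v$ \cite{KSX,WZ}.

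It follows that the Ricci bound in \cite{LW} is needed only on average, and only along lines.

\begin{corollary}\label{lines}
Suppose that $M^n$ is closed and that every line $\gamma$ in $\widetilde M$ satisfies
\[
\limsup_{T\to\infty}\frac1T\int_0^T\Ric(\gamma'(t))\,dt\geq-(n-1).
\]
Then $v\leq n-1$, with equality exactly when $M$ is hyperbolic. This applies in particular if $\Ric+\frac12\mathcal L_Yg\geq-(n-1)g$ for some vector field $Y$ on $M$.
\end{corollary}

The measure $\mu$ also computes the first variation of $v$. This leads to a strict monotonicity statement in all dimensions, in the spirit of Manning's theorem for negatively curved surfaces \cite{M2}.

\begin{corollary}\label{flow}
Let $g_t$ be a smooth family of metrics with $\partial_tg\geq-2\Ric$ on a closed manifold whose fundamental group has exponential growth. Then $\frac{n-1}{2}v(g_t)^{-2}-t$ is nondecreasing. If it is constant on an interval of positive length, then $g_t$ has constant curvature there.
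\end{corollary}

We deduce Theorem \ref{main} from an effective estimate which needs no group action. On a complete manifold $X^n$ with base point $o$, define the \emph{weighted volume entropy}
\[
v_*=\limsup_{r\to\infty}\frac1r\ln\int_{B_r}\exp\Big(\frac12\int_0^{d(o,x)}\big(\Ric(\varphi_tw_x)+n-1\big)\,dt\Big)dx .
\]
If $\Ric\geq-(n-1)$, the weight is at least $1$, so $v_*$ dominates the volume growth rate.

\begin{theorem}\label{gap}
Let $X^n$ be complete with $|\Rm|,|\nabla\Rm|\leq L$, where $L\geq1$. Then $v_*\leq n-1$. Suppose moreover that, for some $D\geq1$ and $0<\kappa\leq1$, every closed ball of radius $D$ contains a point with a sectional curvature $K$ such that $|K+1|\geq\kappa$. Then
\[
v_*\leq n-1-\big(\kappa e^{-D}/L\big)^{C(n)} .
\]
\end{theorem}

Thus for the universal covering of any closed manifold, $v_*=n-1$ exactly when the manifold is hyperbolic. The bound $v_*\leq n-1$ by itself follows from a form of Bishop's inequality due to Kwong \cite{Kw}. Paternain and Petean \cite{PP} proved the corresponding bound for the topological pressure when $K\leq1$.

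On closed manifolds we can determine the exact order of the gap. Let $Z$ be the difference between $\Rm$ and the curvature tensor of constant curvature $-1$ built from the same metric. Put
\[
\|Z\|_{-1/2}^2=\frac1{\vol M}\int_M\big\langle(1+\nabla^*\nabla)^{-1/2}Z,Z\big\rangle .
\]

\begin{theorem}\label{stab}
There is $k_0=k_0(n)$ with the following property. If $M^n$ is closed, $\operatorname{diam}M\leq D$, and $|\nabla^j\Rm|\leq L$ for $0\leq j\leq k_0$, then the weighted volume entropy of $\widetilde M$ satisfies
\[
C^{-1}\|Z\|_{-1/2}^2\leq n-1-v_*\leq C\|Z\|_{-1/2}^2,\qquad C=C(n,L,D).
\]
\end{theorem}

By (\ref{remainder}) below, Theorems \ref{gap} and \ref{stab} both give remainder terms in (\ref{ineq}).

There is also a K\"ahler version. Let $H(w)$ denote the holomorphic sectional curvature.

\begin{theorem}\label{kahler}
For every closed K\"ahler manifold of complex dimension $m$ with $v>0$,
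\[
v^2\leq-m\int_{SM}(2\Ric-H)\,d\mu ,
\]
with equality if and only if $H$ is constant.
\end{theorem}

The bisectional curvature bound in \cite[Theorem 3]{LW} implies $H\geq-4$ and $\Ric-H\geq-2(m-1)$, hence $2\Ric-H\geq-4m$. So Theorem \ref{kahler} contains that result. Comparison theorems which treat $H$ and $\Ric-H$ separately appear in \cite{NZ,Kw}.

Section 2 contains the basic properties of $\mu$ and a weighted Bishop inequality with a remainder. In Section 3 we prove Theorems \ref{gap} and \ref{main} and the corollaries, by elementary arguments. Theorem \ref{stab} is proved in Section 4 and Theorem \ref{kahler} in Section 5.

\section{The measure and the weighted volume}

We write $\langle\,\cdot\,\rangle_r$ for the mean over $x\in B_r$. In statements about $\mu$, limits in $r$ are taken along the sequence which defines $\mu$.

\begin{proposition}\label{mu}
The measure $\mu$ is invariant and carried by lines. For every continuous function $\psi$ on $SM$,
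\begin{equation}\label{mean}
\int\psi\,d\mu=\lim\frac1r\Big\langle\int_0^{d(o,x)}\psi(\varphi_tw_x)\,dt\Big\rangle_r .
\end{equation}
\end{proposition}

\begin{proof}
Invariance holds because $\mu_r$ is a time average. Since $v>0$, we have $\vol B_{(1-\varepsilon)r}/\vol B_r\to0$ for each $\varepsilon>0$. Hence $\langle r-d(o,x)\rangle_r=o(r)$, which gives (\ref{mean}). For fixed $T$, the vectors whose lifted geodesics minimize on $[-T,T]$ form a closed set. It contains $\varphi_tw_x$ for $T\leq t\leq d(o,x)-T$. So its $\mu_r$-measure tends to $1$, and its $\mu$-measure is $1$.
\end{proof}

Now let $X$ be complete with $|\Rm|,|\nabla\Rm|\leq L$, $L\geq1$. For endomorphisms, $\|\cdot\|$ is the operator norm and $|\cdot|$ the Hilbert--Schmidt norm. Let $R_w=R(\cdot,w)w$ be the Jacobi operator on $w^\perp$. Let $\Theta_w$ be a continuous field of symmetric endomorphisms of $w^\perp$, parallel along geodesics, with $I\leq\Theta\leq2I$. \emph{In Sections 3 and 4 we take $\Theta=I$.} Set
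\[
E_w=R_w+\Theta_w^2,\qquad f=\tfrac12\tr(\Theta^{-1}E),\qquad F(x)=\int_0^{d(o,x)}f(\varphi_tw_x)\,dt .
\]
When $\Theta=I$, the weight in the definition of $v_*$ is $e^F$.

In a parallel frame along a geodesic, let $A$ solve $A''+RA=0$ with $A(0)=0$ and $A'(0)=I$. Before the first conjugate point, $U=A'A^{-1}$ is symmetric and $U'+U^2+R=0$. Thus $V=U-\Theta$ satisfies
\begin{equation}\label{ric}
V'+V^2+\Theta V+V\Theta+E=0 .
\end{equation}
Along the minimizing geodesic from $o$ to $x$, put
\[
\cD(x)=\int_1^{d(o,x)-1}|V|^2dt,
\]
with $\cD(x)=0$ if $d(o,x)<2$. We always discard the cut locus, which is a null set.

\begin{lemma}\label{bishop}
We have $\|U\|\leq2\sqrt L$ on $[1,d(o,x)-1]$, and
\begin{equation}\label{wb}
\int_{B_r}e^{F+\cD/4}\,dx\leq C(n,L)\,e^{r\tr\Theta}
\end{equation}
provided $\tr\Theta$ is constant.
\end{lemma}

\begin{proof}
Let $d=d(o,x)\geq2$. For a parallel unit field $y$, the function $u=\langle Uy,y\rangle$ is finite on $(0,d]$ and satisfies $u'+u^2\leq L$. By comparison,
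\[
-\sqrt L\coth\big(\sqrt L(d-t)\big)\leq u(t)\leq\sqrt L\coth(\sqrt L\,t).
\]
This gives the first claim. It also gives $\det A(d)\leq C\det A(d-1)$, while $\det A(1)\leq C$ by Bishop's inequality. Since $(\ln\det A)'=\tr\Theta+\tr V$, equation (\ref{ric}) yields
\begin{equation}\label{id}
\big(\ln\det A+\tfrac12\tr(\Theta^{-1}V)\big)'+f=\tr\Theta-\tfrac12\tr(\Theta^{-1}V^2)\leq\tr\Theta-\tfrac14|V|^2 .
\end{equation}
Integrating over $[1,d-1]$, we get $e^{F+\cD/4}\det A(d)\leq Ce^{d\tr\Theta}$. Now integrate in polar coordinates.
\end{proof}

In particular $v_*\leq n-1$. The remainder $\cD$ controls the whole Jacobi operator, in the following sense.

\begin{lemma}\label{detect}
If $1\leq t_0\leq d(o,x)-2$ and $\|E(t_0)\|\geq b$, where $0<b\leq1$, then
\[
\int_{t_0}^{t_0+1}|V|^2dt\geq\frac{b^5}{3000L^3}.
\]
\end{lemma}

\begin{proof}
Let $\ell=b/(2L)$. As $\|E'\|\leq L$, there is a parallel unit field $y$ with $|\langle Ey,y\rangle|\geq b/2$ on $[t_0,t_0+\ell]$. Evaluate (\ref{ric}) on $y$, multiply by $\sin(\pi(t-t_0)/\ell)$, and integrate by parts. Since
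\[
\|V^2+\Theta V+V\Theta\|=\|UV+V\Theta\|\leq4L\|V\|\leq2\|V\|/\ell,
\]
we obtain $b\ell/\pi\leq(6/\ell)\int_{t_0}^{t_0+\ell}|V|\,dt$. By Cauchy--Schwarz, $\int|V|^2\geq b^2\ell^3/(36\pi^2)$.
\end{proof}

\section{The gap and rigidity theorems}

By Section 2, only geodesics along which $R_w$ is usually close to $-I$ can contribute a growth rate near $n-1$. We show that there are too few of these, because their directions form a porous set. The guiding principle is that of Bowen and Ruelle \cite{BR}: volume escapes exponentially fast from a hyperbolic set which is not an attractor.

In this section $c$ and $C$ are positive constants depending only on $n$. Put
\[
\cE(w,T)=\int_0^T\|E_{\varphi_tw}\|\,dt .
\]
Note that $E_{-w}=E_w$ and $\|E_w\|\leq2L$. We give each tangent space $T_xX$ the hyperbolic metric $g_{\mathbb H}=dt^2+\sinh^2t\,dw^2$ in polar coordinates. A map is \emph{$\eta$-isometric} at a point if its differential there multiplies lengths by factors in $[1-\eta,1+\eta]$.

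\begin{lemma}\label{tube}
Let $w\in S_xX$ and $\cE(w,T)\leq\eta$, where $\eta>0$.
\begin{enumerate}
\item If $\eta\leq1/2$, then $\exp_x:(T_xX,g_{\mathbb H})\to X$ is $\eta$-isometric at $tw$ for $0<t\leq T$.
\item If $\eta\leq1/4$, $w'\in S_xX$ and $\angle(w,w')\leq\eta e^{-T}/(10L)$, then $\cE(w',T)\leq2\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have
\[
A(t)=\sinh t\,I-\int_0^t\sinh(t-s)E(s)A(s)\,ds,\qquad\sinh(t-s)\sinh s\leq\tfrac12\sinh t .
\]
Gronwall's inequality gives $\|A(t)/\sinh t-I\|\leq e^{\eta/2}-1\leq\eta$. With the Gauss lemma this proves (1). From $A''=(I-E)A$ we also get $\|A\|+\|A'\|\leq e^{t+\eta}\leq2e^t$.

Extend $E_w$ to the whole tangent space as $R(\cdot,w)w+I-w\otimes w$. Along a curve $(x(s),w(s))$ in $SX$, its covariant derivative has norm at most $4L(|x'|+|\nabla_sw|)$. Let $w_s$ be the unit speed arc from $w$ to $w'$. As long as $\cE(w_s,T)\leq1/2$, it follows that
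\[
\Big|\frac d{ds}\cE(w_s,T)\Big|\leq\int_0^T8Le^t\,dt\leq8Le^T\quad\text{for a.e. }s.
\]
By continuity, $\cE(w_s,T)\leq1.8\,\eta$ on the whole arc.
\end{proof}

\begin{lemma}\label{curv}
Suppose a smooth map from a unit ball of $\mathbb H^n$ to $X$ is everywhere $\eta$-isometric, with $\eta\leq c(\kappa/L)^6$. Then all sectional curvatures at the image of the center satisfy $|K+1|<\kappa$.
\end{lemma}

\begin{proof}
Let $p$ be the center and $g$ the pulled back metric. Small $g$-balls about $p$ have volume comparable to Euclidean balls. So the injectivity radius at $p$ is at least $c/\sqrt L$, by the local estimate of \cite[\S4]{CGT}. Take $g$-orthonormal vectors $u_1,u_2$ at $p$ spanning a plane of curvature $K$. For $\rho\leq c/L$, put $x_\pm=\exp_p(\pm\rho u_1)$ and $y=\exp_p(\rho u_2)$. Then $d_g(x_+,x_-)=2\rho$, and the expansion of $g$ in normal coordinates gives
\[
d_g(y,x_\pm)^2=2\rho^2-\tfrac13K\rho^4+O(L\rho^5).
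\]
The hyperbolic distances between $p,x_\pm,y$ differ from their $g$-distances by factors $1+O(\eta)$. Hence
\[
\cosh d_{\mathbb H}(y,x_\pm)=1+\rho^2+\tfrac16(1-K)\rho^4+O(L\rho^5+\eta\rho^2).
\]
By the hyperbolic law of cosines, the hyperbolic angle at $p$ between $x_+$ and $x_-$ is $\pi-O(\sqrt\eta)$. Applying that law again gives
\[
\cosh d_{\mathbb H}(y,x_+)+\cosh d_{\mathbb H}(y,x_-)=2\cosh^2\rho+O(\sqrt\eta\,\rho^2).
\]
Since $\cosh^2\rho=1+\rho^2+\rho^4/3+O(\rho^6)$, we conclude that $|K+1|\leq C(L\rho+\sqrt\eta/\rho^2)$. Take $\rho$ to be a small dimensional multiple of $\kappa/L$.
\end{proof}

Assume now all the hypotheses of Theorem \ref{gap}, and set
\[
Q=Le^D/\kappa,\qquad a=c(\kappa/L)^6,\qquad\delta=a/(100L).
\]
Here $c$ is so small that $a\leq1/(8n)$ and Lemma \ref{curv} applies with $\eta=4a$. Since $Q\geq e$, dimensional constants can be absorbed into powers of $Q$. Call a subset of $X$ \emph{small} if its diameter is at most $\delta$. Call a geodesic segment \emph{good} if the integral of $\|E\|$ along it is at most $a/4$.

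\begin{proposition}\label{count}
There is a number $N$, $2\leq N\leq Q^C$, such that for every small set $\Omega$, the endpoints of the good segments of length $N$ starting in $\Omega$ can be covered by at most $e^{(n-1)N-2}$ small sets.
\end{proposition}

\begin{proof}
The number $N\geq2$ will be chosen in Step 3. Fix $x\in\Omega$ and put
\[
N'=N+2\delta,\qquad G=\{u\in S_xX:\cE(u,N')\leq2a\}.
\]

\emph{Step 1. Each endpoint $y$ equals $\exp_x(tu)$ for some $u\in G$ and $|t-N|\leq2\delta$.}

Reverse the good segment, so that its starting point is $x'=\exp_y(Nw)\in\Omega$. Then $\cE(w,N')\leq a/4+4L\delta\leq a/2$. Every point $tw'$ of the $g_{\mathbb H}$-ball of radius $2\delta$ about $Nw$ satisfies $|t-N|\leq2\delta$ and
\[
\angle(w,w')\leq\frac{2\delta}{\sinh(N-2\delta)}\leq5\delta e^{-N'}=\frac a2\cdot\frac{e^{-N'}}{10L}.
\]
By Lemma \ref{tube}, $\cE(w',N')\leq a$, and $\exp_y$ is $a$-isometric on this ball. A shortest path from $x'$ to $x$ therefore lifts to a path from $Nw$ of length at most $\delta/(1-a)<2\delta$. So $x=\exp_y(tw')$ for some $tw'$ in the ball. Reversing this geodesic gives $y=\exp_x(tu)$ with $\cE(u,N')\leq a+8L\delta\leq2a$.

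\emph{Step 2. Put $D'=2D+1$ and $\beta=ae^{-2D'}/(20L)$. If $4e^{2D'-N}\leq s\leq1$, then every cap of radius $s$ in $S_xX$ contains a point at distance more than $\beta s$ from $G$.}

Suppose this fails for the cap centered at $u$. Let $T=D'+\ln(4/s)$. Then
\[
T+D'\leq N,\qquad\beta s=2a\,e^{-(T+D')}/(10L).
\]
So $\cE(\cdot,T+D')\leq4a$ on the whole cap, by Lemma \ref{tube}(2). Seen from the origin, the $g_{\mathbb H}$-ball of radius $D'$ about $Tu$ has angular radius
\[
\arcsin(\sinh D'/\sinh T)\leq2e^{D'-T}=s/2 .
\]
Hence $\exp_x$ is $4a$-isometric on this ball. By path lifting, each point within distance $D$ of $\exp_x(Tu)$ has a preimage within distance $2D$ of $Tu$. Lemma \ref{curv} now gives $|K+1|<\kappa$ throughout a closed ball of radius $D$ in $X$, contrary to the hypothesis.

\emph{Step 3. Counting.}

Identify $S_xX$ with the boundary of a cube by radial projection. Subdivide each of its $2n$ faces repeatedly into $k^{n-1}$ equal cubes. A cell of generation $i$ contains a cap of radius $c_1k^{-i}$ and has diameter at most $C_1k^{-i}$, where $c_1\leq1\leq C_1$ depend only on $n$. Take $k=\lceil C_1/(c_1\beta)\rceil$. For an integer $j$ to be fixed, define $N$ by $c_1k^{-j}=4e^{2D'-N}$.

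By Step 2, each cell of generation less than $j$ has a child disjoint from $G$. So $G$ is covered by $2n(k^{n-1}-1)^j$ cells of generation $j$. Subdividing further, we cover $G$ by at most
\[
C\delta^{1-n}(1-k^{1-n})^je^{(n-1)N}
\]
caps of radius $\delta e^{-N}/10$ centered in $G$. On each such cap $\cE(\cdot,N')\leq4a$, by Lemma \ref{tube}(2). Divide $[N-2\delta,N+2\delta]$ into eight equal intervals. By Lemma \ref{tube}(1), the map $(u,t)\mapsto\exp_x(tu)$ sends the product of a cap and an interval to a set of diameter at most
\[
\frac\delta2+\frac32\sinh N'\cdot\frac{\delta e^{-N}}5\leq\delta .
\]
By Step 1, the endpoints are thus covered by at most $C_2\delta^{1-n}\exp(-jk^{1-n})e^{(n-1)N}$ small sets, with $C_2=C_2(n)\geq1$. Choose $j=\lceil k^{n-1}\ln(e^2C_2\delta^{1-n})\rceil$. Then $1/\delta$, $k$, $j$ and $N$ are all at most $Q^C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
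By the Bishop--Gromov inequality, the endpoints of \emph{all} segments of length $N$ starting in a small set can be covered by $e^\Lambda$ small sets, where $1\leq\Lambda\leq Q^C$. Put
\[
\theta=\frac1{2(\Lambda+nLN)},\qquad\varepsilon=\frac{(a/4N)^5}{3000L^3}.
\]
For $x$ with $qN\leq d(o,x)<(q+1)N$, cut the initial part of the geodesic from $o$ to $x$ into $q$ blocks of length $N$. We estimate the integral of $e^F$ over this shell in two parts. Constants $C'$ are independent of $q$.

First consider the points for which at least $\theta q$ blocks are not good. Each such block contains a time at which $\|E\|\geq a/(4N)$. Lemma \ref{detect} applies at that time, unless the block is the first or the last. The resulting unit intervals cover each time at most twice, so $\cD(x)\geq\varepsilon(\theta q-2)/2$. By (\ref{wb}), these points contribute at most
\[
C'\exp\big(q[(n-1)N-\varepsilon\theta/8]\big).
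\]

For the other points there are at most $2^q$ patterns of good blocks. Fix one pattern and cover the endpoints block by block, starting from $\{o\}$. By Proposition \ref{count}, the positions at time $qN$ lie in at most $\exp(q[(n-1)N-2+\Lambda\theta])$ small sets. The $N$-neighborhood of a small set has volume at most $C'$. Since $|f|\leq\frac{n-1}2\|E\|\leq nL$, we also have $F(x)\leq q/4+nLN\theta q+C'$. So these points contribute at most
\[
C'\exp\big(q[(n-1)N-2+\ln2+\tfrac14+\tfrac12]\big)\leq C'\exp\big(q[(n-1)N-\tfrac12]\big).
\]

Summing over $q$ gives $v_*\leq n-1-\varepsilon\theta/(8N)\leq n-1-Q^{-C}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{lines}]
Both sides of (\ref{ineq}) scale in the same way, so we may assume $v=n-1$. By Jensen's inequality, $\ln\int_{B_r}e^F\geq\ln\vol B_r+\langle F\rangle_r$. Together with (\ref{mean}), this gives $v_*\geq v+\int f\,d\mu$, that is,
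\begin{equation}\label{remainder}
-\int\Ric\,d\mu-(n-1)\geq2(n-1-v_*).
\end{equation}
By Theorem \ref{gap}, applied to $\widetilde M$ with $D\geq\operatorname{diam}M$, the right side is nonnegative, and it is positive unless $K\equiv-1$. Conversely, constant curvature gives equality in (\ref{ineq}).

In Corollary \ref{lines} we may assume $v>0$. Proposition \ref{mu} and Birkhoff's theorem give $\int\Ric\,d\mu\geq-(n-1)$, and Theorem \ref{main} applies. Finally, $\frac12\mathcal L_Yg(\gamma',\gamma')$ is the derivative of the bounded function $\langle Y,\gamma'\rangle$, so its time average vanishes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{flow}]
Let $g,g'$ be two metrics and let $\mu$ be a measure constructed from $g$. For $s>v(g')$, the function $e^{-sd_{g'}(o,\cdot)}$ is integrable on $\widetilde M$. So by Jensen's inequality, $\ln\vol B_r-s\langle d_{g'}(o,x)\rangle_r$ is bounded above. Estimate $d_{g'}(o,x)$ by the $g'$-length of the $g$-geodesic and use (\ref{mean}). This gives
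\[
v(g)\leq v(g')\int|w|_{g'}\,d\mu ,
\]
with equality for $g'=g$. The function $v(t)=v(g_t)$ is locally Lipschitz, by comparison of metrics. Wherever it is differentiable, we therefore have
\[
v'=-\frac v2\int\partial_tg(w,w)\,d\mu\leq v\int\Ric\,d\mu\leq-\frac{v^3}{n-1}.
\]
(In negative curvature the first identity is that of \cite{KKW}.) By Theorem \ref{main}, the last inequality is strict unless $g_t$ has constant curvature. Integration completes the proof.
\end{proof}

\section{The stability theorem}

In this section we prove Theorem \ref{stab}. We write $\asymp$ for equality up to uniform multiplicative constants, and $P$ for topological pressure. We begin with a lemma on a two-sided mixing subshift of finite type $(\Sigma,\sigma)$. Put $S_lh=\sum_{i<l}h\circ\sigma^i$.

\begin{lemma}\label{sft}
Let $\psi$ and $h$ range over a bounded set in a H\"older space on $\Sigma$, with $P(\psi)=0$ and $h\geq0$. Let $\nu$ be the equilibrium state of $\psi$. Then $P(\psi-h)\leq-c\int h\,d\nu$ with a uniform $c>0$.
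\end{lemma}

\begin{proof}
The Gibbs property $\nu[x_0\dots x_{l-1}]\asymp e^{S_l\psi(x)}$ holds with uniform constants \cite[Chapter 1]{B}. It has three consequences:
\begin{enumerate}
\item nonempty cylinders of length $l$ have measure at least $e^{-Cl}$;
\item for some $p=p(\Sigma)$, two cylinders on blocks of coordinates with $p$ places between them satisfy $\nu(\mathcal C\cap\mathcal C')\geq c\,\nu(\mathcal C)\nu(\mathcal C')$;
\item $P(\psi-h)=\lim\frac1l\ln\int e^{-S_lh}d\nu$.
\end{enumerate}
We may assume $s=\max h>0$. By H\"older continuity and (1), $\int h\,d\nu\geq cs^C$. Let $h_l$ be the minimum of $h$ on cylinders with coordinates in $[-l,l]$. We can then choose $l\geq p+1$, with $l\leq C\ln(2+1/s)$, such that $\int h_l\,d\nu\geq\frac12\int h\,d\nu$.

The function $\Phi=S_lh_l$ depends on $3l$ consecutive coordinates, and $0\leq\Phi\leq ls\leq C$. Hence $\int(1-e^{-\Phi})d\nu\geq cl\int h\,d\nu$. Apply (2) successively to the translates of $\Phi$ by multiples of $3l+p$. This gives
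\[
\int e^{-S_{q(3l+p)}h}d\nu\leq\int\prod_{i<q}e^{-\Phi\circ\sigma^{i(3l+p)}}d\nu\leq\Big(1-cl\int h\,d\nu\Big)^q .
\]
The claim follows from (3).
\end{proof}

Fix a hyperbolic metric $g_0$ on $M$. In the next two lemmas $g$ ranges over a small $C^{k_0}$-neighborhood of $g_0$, with $k_0=k_0(n)$ large. Let $\lambda$ be the Liouville probability measure of $g$. We now let $U$ be the unstable solution of the Riccati equation on $SM$, that is, the shape operator of the horospheres, and put $V=U-I$. Equation (\ref{ric}) still holds, and $\|V\|\leq1$ everywhere. Moreover $U$ is uniformly H\"older. Indeed, $U(w)$ is determined up to $O(e^{-t})$ by the curvature along $\varphi_{[-t,0]}w$, which is $Ce^{Ct}$-Lipschitz in $w$.

\begin{lemma}\label{press}
We have $c\int|V|^2d\lambda\leq n-1-v_*\leq\frac12\int|V|^2d\lambda$.
\end{lemma}

\begin{proof}
In negative curvature, $F(x)$ changes by a bounded amount when $x$ moves a bounded distance. The critical exponent of the Poincar\'e series weighted by $e^F$ is $P(f)$ \cite[Theorem 6.1]{PPS}, and this is positive near $g_0$. So $v_*=P(f)$. The trace of (\ref{ric}) shows that $f+\tr V+\frac12|V|^2$ is a derivative along the flow. Therefore
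\[
\Delta:=n-1-v_*=-P\big(-\tr U-\tfrac12|V|^2\big).
\]
The potential $-\tr U$ has pressure $0$ and equilibrium state $\lambda$ \cite{BR}. The upper bound now follows from the variational principle.

For the lower bound, code the geodesic flow of $g_0$ by a suspension over a mixing subshift $\Sigma$ \cite{BR}. By structural stability, the flow of $g$ is orbit equivalent to it, and the equivalence and its time change are uniformly H\"older \cite{LMM,KKPW}. So all these flows are coded over the same $\Sigma$, with roof functions $\tau$ which are uniformly H\"older and bounded away from $0$.

Let $\psi$ and $h$ be the integrals of $-\tr U$ and $\frac12|V|^2$ from the base to the roof. They are uniformly H\"older. By \cite[\S3]{BR}, $P(\psi)=0$, the equilibrium state $\nu$ of $\psi$ suspends to $\lambda$, and $P(\psi-h+\Delta\tau)=0$. Lemma \ref{sft} gives
\[
\Delta\max\tau\geq-P(\psi-h)\geq c\int h\,d\nu\asymp\int|V|^2d\lambda .\qedhere
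\]
\end{proof}

The next step adapts the ellipticity argument for geodesic X-ray transforms; compare \cite{SU,GKL}.

\begin{lemma}\label{xray}
We have $\int|V|^2d\lambda\asymp\|Z\|_{-1/2}^2$.
\end{lemma}

\begin{proof}
For a field $W$ of algebraic curvature tensors, put $E^W_w=W(\cdot,w)w$, so that $E=E^Z$. Let $\mathbf X$ be covariant differentiation along the geodesic flow. It generates a unitary group on the endomorphism fields in $L^2(\lambda)$, so $(\mathbf X+2)^{-1}$ has norm at most $1/2$. By (\ref{ric}), $V=-(\mathbf X+2)^{-1}(E+V^2)$. Hence
\begin{equation}\label{res}
\tfrac12\|V\|_{L^2}\leq\|(\mathbf X+2)^{-1}E\|_{L^2}\leq\tfrac32\|V\|_{L^2}.
\end{equation}

Choose an even $\zeta\in C_c^\infty(\mathbb R)$ with $\zeta(0)=1$ and $\widehat\zeta\geq0$, supported where $|t|$ is less than half the injectivity radius of $g_0$. Put $\chi(t)=\zeta(t)e^{-2|t|}$. Then $\widehat\chi$ is a multiple of the convolution of $\widehat\zeta$ with $(4+s^2)^{-1}$, so $\widehat\chi(s)\asymp(4+s^2)^{-1}$. By the spectral theorem,
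\begin{equation}\label{normal}
\|(\mathbf X+2)^{-1}E^W\|_{L^2}^2\asymp\int\chi(t)\big(e^{t\mathbf X}E^W,E^W\big)_{L^2}dt=:(\mathcal N_gW,W).
\end{equation}
At $(x,\exp_xtw)$, the kernel of the symmetric operator $\mathcal N_g$ is $t^{1-n}$ times a smooth function of $(x,w,t)$, $t\geq0$. So $\mathcal N_g$ is a classical pseudodifferential operator of order $-1$. Its principal symbol at $(x,\xi)$ is a positive multiple of the quadratic form
\[
W\longmapsto|\xi|^{-1}\int_{S_xM\cap\xi^\perp}|W(\cdot,w)w|^2\,dw .
\]
Every $2$-plane meets $\xi^\perp$ nontrivially. If the form vanishes at $W$, then all sectional curvatures of $W$ vanish, and so $W=0$. Thus $\mathcal N_g$ is elliptic. By (\ref{normal}) it is positive on nonzero smooth fields. It follows that $(\mathcal N_gW,W)\asymp\|W\|_{-1/2}^2$.

Finally, identify the bundles for $g$ and $g_0$ by the canonical isometry. The norm of a pseudodifferential operator from $H^{-1/2}$ to $H^{1/2}$ is bounded by finitely many symbol seminorms, whose order depends only on $n$. So $\mathcal N_g$ depends continuously on $g\in C^{k_0}$ in this norm, and the constants are uniform near $g_0$. Take $W=Z$ and use (\ref{res}).
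\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
Both quantities vanish for hyperbolic metrics and are positive otherwise. Suppose their ratio tends to $0$ or $\infty$ along a sequence $M_i$ satisfying the hypotheses. Let $\kappa_i=\max_{M_i}|K+1|$. After passing to a subsequence, there are two cases.

Suppose $\inf\kappa_i>0$. By Theorem \ref{gap} and $v_*\geq0$, we have $n-1-v_*\asymp1$. The bound on $\nabla Z$ and the Bishop--Gromov inequality bound the mean of $|Z|^2$ from below. Interpolating with the $H^1$ bound on $Z$ gives $\|Z\|_{-1/2}\asymp1$, a contradiction.

Suppose $\kappa_i\to0$. The Margulis lemma bounds $\vol M_i$ from below. By Cheeger--Gromov compactness, a subsequence converges in $C^{k_0}$, modulo diffeomorphisms, to a closed hyperbolic manifold. Lemmas \ref{press} and \ref{xray} give a contradiction.
\end{proof}

\begin{remark}
The exponential dependence on $D$ in Theorem \ref{gap} is necessary. The upper bound of Lemma \ref{press} and (\ref{res}) need only curvature close to $-1$, and they give $n-1-v_*\leq\frac12\int|E|^2d\lambda$. Congruence coverings of an arithmetic hyperbolic manifold have volume at least $e^{c\operatorname{diam}}$. A fixed small perturbation of the metric in one unit ball of each covering yields examples with $\kappa$ and $L$ fixed and $n-1-v_*\leq Ce^{-cD}$.
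\end{remark}

\section{The K\"ahler case}

The complex hyperbolic model has two expansion rates, so we replace the porosity argument by smooth ergodic theory. The following lemma holds on every closed manifold with $v>0$.

\begin{lemma}\label{ent}
The entropy of $\mu$ satisfies $h_\mu(\varphi_1)\geq v$.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be a finite partition of $SM$ into sets of small diameter with $\mu$-null boundaries. Put $l=\lfloor r\rfloor$, $\mathcal P^l=\bigvee_{i<l}\varphi_{-i}\mathcal P$ and $\alpha_r'=\int_0^1(\varphi_s)_*\alpha_r\,ds$. Then $\frac1l\sum_{i<l}(\varphi_i)_*\alpha'_r\to\mu$.

Fix $s\in[0,1]$, and suppose $\varphi_sw_x$ and $\varphi_sw_y$ lie in the same atom of $\mathcal P^l$. On $[0,r]$ the two geodesics stay within half the injectivity radius of each other in $M$. Their lifts start at $o$, so they stay equally close in $\widetilde M$. The points $x\in B_r$ belonging to one atom therefore lie in a bounded neighborhood of a segment of length $r$, which has volume at most $Cr$.

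Thus each atom has $\alpha'_r$-measure at most $Cr/\vol B_r$, and the entropy of $\mathcal P^l$ with respect to $\alpha_r'$ is at least $vr-o(r)$. Misiurewicz's argument \cite[proof of Theorem 8.6]{Wa} now gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kahler}]
Scale the metric so that $v=2m$. Let $\Theta_w$ be $2$ on $Jw$ and $1$ on $\{w,Jw\}^\perp$. This field is parallel along geodesics, and
\[
\tr\Theta=2m,\qquad f=\tfrac14(2\Ric-H)+m .
\]
Jensen's inequality applied to (\ref{wb}) gives
\[
\int f\,d\mu+\limsup\frac{\langle\cD\rangle_r}{4r}\leq0 .
\]
This proves the inequality. Equality holds if $H$ is constant.

Conversely, assume equality. Then $\langle\cD\rangle_r=o(r)$. Fix $0<b\leq1$. By Lemma \ref{detect}, the geodesic from $o$ to $x$ spends time at most $3+3000L^3b^{-5}\cD(x)$ in the open set $\{\|E\|>b\}$. So this set is $\mu$-null. Hence $R=-\Theta^2$ on the compact invariant set $\mathcal K=\operatorname{supp}\mu$.

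Along $\mathcal K$ the Jacobi equation is $Y''=\Theta^2Y$. Thus $\mathcal K$ is uniformly hyperbolic, with unstable and stable spaces $\{Y'=\pm\Theta Y\}$. For both $\varphi_1$ and $\varphi_{-1}$, the positive Lyapunov exponents add up to $2m$. By Lemma \ref{ent} and Ruelle's inequality, the entropy of $\mu$ equals this sum.

We now use a theorem of Ledrappier and Young \cite[Theorem A and Corollary 6.1.4]{LY}: for a $C^2$ diffeomorphism of a closed manifold, an invariant measure with equality in Ruelle's inequality has absolutely continuous conditional measures on unstable manifolds, with positive densities. So for $\mu$-a.e.\ $w$, the set $\mathcal K$ contains a neighborhood of $w$ in its unstable manifold. By recurrence and uniform expansion, it contains the whole unstable manifold. The same holds for stable manifolds. Local stable and unstable manifolds vary continuously on a hyperbolic set, so $\mathcal K$ contains those of each of its points.

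The last step is standard; compare \cite{BV}. Starting at $w\in\mathcal K$, move in the local unstable manifold, then in the local stable manifold of the point reached, and then along the flow. This defines a continuous injection of a ball of dimension $\dim SM$ into $\mathcal K$. By invariance of domain, $\mathcal K$ is open. Since $SM$ is connected, $\mathcal K=SM$, and so $H\equiv-4$.
\end{proof}

Two questions are left open here. First, the constants in Theorems \ref{gap} and \ref{stab} depend on derivatives of the curvature, so these theorems do not contain the almost rigidity theorem of \cite{CRX}. We do not know whether $v_*$ close to $n-1$ forces $M$ to carry a hyperbolic metric when only a diameter bound and an arbitrary lower Ricci bound are fixed. Second, we do not know whether Theorem \ref{kahler} has a sharp version involving only $\int\Ric\,d\mu$.

\end{document}
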